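\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem*{thm-}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\wt}{\widetilde}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\SLt}{\widetilde{\mathrm{SL}}_2}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[Nonnegative scalar curvature on ends]{A mod 2 index obstruction to nonnegative scalar curvature on ends of four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
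It is shown that if $N$ is a closed orientable 3-manifold and $N\times[0,\infty)$ has a complete metric of nonnegative scalar curvature, then each prime summand of $N$ has virtually solvable fundamental group. Consequently $\R^4$ is, up to homeomorphism, the only interior of a compact contractible 4-manifold with such a metric. The obstruction is a mod 2 index of the Dirac operator on an infinite cover, and it requires no control of the geometry at infinity.
\end{abstract}
\maketitle

\section*{Introduction}
{\renewcommand{\theequation}{I.\arabic{equation}}

Gromov and Lawson \cite{GL} showed that the topology of a single end can prevent a complete manifold from having uniformly positive scalar curvature. In dimension four, Chodosh, M\'aximo and Mukherjee \cite{CMM} used this phenomenon to prove that the interior of a compact contractible manifold has such a metric only if it is homeomorphic to $\R^4$. Without a uniform lower bound the problem changes character, since $T^{n-1}\times[0,\infty)$ has complete metrics of positive scalar curvature. Gromov conjectured \cite[\S3.10.2]{Gromov} that open handlebodies of genus at least two nevertheless have none. This was proved under a bounded geometry hypothesis by Chodosh, Lai and Xu \cite{CLX}, under an area growth hypothesis by Lott \cite{Lott}, and in general by You and Zhang, who went on to classify the open 3-manifolds of positive scalar curvature; see \cite{YZ} and the references there. These arguments rest on the Gauss--Bonnet theorem for cross sections of the end.

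Lott \cite[\S4]{Lott} raised the corresponding problem one dimension higher: for which closed 3-manifolds $N$ does $N\times[0,\infty)$ have a complete metric of positive scalar curvature? He constructed one when $N$ is modeled on $S^3$, $S^2\times\R$, $\R^3$ or $\Nil$, and left open the geometries $H^3$, $H^2\times\R$, $\SLt$ and $\Sol$. He also pointed out that the usual index obstructions treat a torus and a surface of higher genus alike, so that it was unclear whether index theory has anything to say about the question.

Here we give an index obstruction which does tell them apart. Let $\Sigma$ be a closed oriented surface of genus at least two, $N$ a closed spin manifold of dimension $3$ mod $8$, and $f:N\to\Sigma$ a smooth map. A regular fiber of $f$ is a spin manifold of dimension $1$ mod $8$, and we write $\alpha(N,f)\in\Z/2$ for its $\alpha$-invariant. When $\dim N=3$, this is the parity of the number of circles in the fiber which carry the non-bounding spin structure.

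\begin{thm-}
\mbox{}
\begin{enumerate}[{\normalfont (a)}]
\item Let $N$ be a closed connected spin manifold of dimension $3$ mod $8$. If $N\times[0,\infty)$ has a complete metric with $\scal\geq0$, then $\alpha(N,f)=0$ for every map $f$ from $N$ to a closed oriented surface of genus at least two.
\item Let $N$ be a closed connected orientable 3-manifold. If $N\times[0,\infty)$ has a complete metric with $\scal\geq0$, then every prime summand of $N$ has virtually solvable fundamental group, and so is modeled on $S^3$, $S^2\times\R$, $\R^3$, $\Nil$ or $\Sol$.
\item Let $N$ be a closed orientable prime 3-manifold which is not modeled on $\Sol$. Then $N\times[0,\infty)$ has a complete metric with $\scal>0$ if and only if $\pi_1(N)$ is virtually nilpotent.
\item Let $X$ be a compact contractible smooth 4-manifold whose interior has a complete metric with $\scal\geq 0$ outside a compact set. Then the interior of $X$ is homeomorphic to $\R^4$. If $X$ is a Mazur manifold, it is diffeomorphic to the 4-ball.
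\end{enumerate}
\end{thm-}

Thus three of Lott's four geometries are excluded, as are all non-geometric prime manifolds. We do not decide the case of $\Sol$. The existence statement in (c) is Lott's, and (d) removes the uniform lower bound from the theorem of \cite{CMM}. Taking the product with a circle in (a) gives a new proof of the handlebody conjecture.

Part (b) covers the $\SLt$ manifolds, among them all Brieskorn homology spheres with infinite fundamental group. These have zero simplicial volume, and in every finite cover the Seifert fiber is a torsion class, so there is no dual hypersurface along which to reduce the dimension. The invariant $\alpha(N,f)$ depends on the framing of the fiber and can be nonzero even when the fiber is null-homologous.

The following model, which is not used in the proofs, indicates where the obstruction comes from. On $\Sigma\times S^1\times[1,\infty)$, with $\Sigma$ hyperbolic, the metric
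\begin{equation}
 g=dr^2+r^{2p}g_\Sigma+r^{2q}d\theta^2
 \label{E:model}
\end{equation}
has scalar curvature
\[
 \scal=-\frac{2}{r^{2p}}+\frac{1-(2p+q-1)^2-2p^2-q^2}{r^2}.
\]
The second term can be positive only if $p<1$, and then the first dominates. At the borderline $p=1$, the Dirac operator on $\theta$-invariant spinors is of conic type. After lifting to the universal cover $\wt\Sigma$, its indicial roots fill the real line, so it is not Fredholm in the von Neumann sense for any choice of power weight. On the other hand, we will see that $\scal\geq0$ always provides a Fredholm extension in this sense. What is needed is a topological reason for the failure of the Fredholm property, one which survives when \eqref{E:model} is replaced by an arbitrary metric. It is familiar in condensed matter physics that time reversal symmetry keeps a two-dimensional Dirac operator from acquiring spectral gaps \cite{NKR}. The invariant responsible takes values in $\Z/2$, and we use it in the form of Witten's $\mathrm{SU}(2)$ anomaly \cite{Witten}.

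Section~\ref{S:bkg} collects what we need about $\alpha$-invariants, Hardy inequalities and von Neumann dimension. In \S\ref{S:fred} we extend the Dirac operator on a cover to the energy space introduced by Carron \cite{Carron}, and show that it is invertible modulo defect spaces of finite von Neumann dimension. In \S\ref{S:vanish} we use Green's function to build a gauge transformation which carries the invariant $\alpha(N,f)$, nearly commutes with the Dirac operator, and is supported where the defect spaces have little mass. This yields Theorem~\ref{T:vanish}, from which (a)--(d) are deduced in \S\ref{S:ends}. The properties of the mod 2 index are verified in Appendix~\ref{S:app}.
}

\section{Technical background}\label{S:bkg}

\subsection{The $\alpha$-invariant of a map}\label{S:alpha}
A closed spin manifold $C$ of dimension $8k+1$ has a spin bordism invariant $\alpha(C)\in KO^{-8k-1}(\mathrm{pt})=\Z/2$ \cite[\S II.7]{LM}. For a circle it is $1$ on the periodic spin structure and $0$ on the antiperiodic one.

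Let $Y$ be a spin manifold and $h$ a smooth proper map from $Y$ to a connected oriented manifold, with regular fibers of dimension $8k+1$. Such a fiber has a framed normal bundle, hence a spin structure. Its $\alpha$-invariant is independent of the regular value and is unchanged by proper homotopies and by bordisms. This defines $\alpha(N,f)$.

Similarly, let $Y$ be spin of dimension $8k+4$, and let $U:Y\to\Sp(1)=S^3$ be continuous and equal to $1$ outside a compact set. We denote by $\alpha(U)$ the $\alpha$-invariant of the fiber of a smooth approximation over a regular value different from $1$. It is unchanged by compactly supported homotopies.

\subsection{Potentials and Hardy inequalities}\label{S:hardy}
Let $Y$ be a connected noncompact Riemannian manifold without boundary, let $V\geq0$ be smooth and not identically zero, and put $L=d^*d+V$. Choose an exhaustion of $Y$ by compact connected smooth domains $\Omega_j$.

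For a Borel set $E\subset Y$, the solutions of $Lu=V1_E$ on $\Omega_j$ with zero boundary values lie between $0$ and $1$ and increase with $j$, by the maximum principle. They converge locally uniformly to
\begin{equation}
 u_E(p)=\int_E G(p,p')V(p')\,dp',
 \label{E:potential}
\end{equation}
where $G>0$ is the minimal Green's function of $L$. This function $G$ is invariant under the isometries preserving $V$. The potential $u_E$ is $C^1$, satisfies $Lu_E=V1_E$ weakly, and is everywhere positive if $\int_EV>0$.

By a {\em supersolution} we mean a positive, locally Lipschitz function $a$ with $La\geq0$ weakly. The next lemma is the supersolution construction of Hardy weights; see Devyver, Fraas and Pinchover \cite{DFP}.

\begin{lem}\label{L:hardy}
If $a$ and $b$ are supersolutions and $\phi$ is Lipschitz with compact support, then
\[
 \int|d\log(a/b)|^2\phi^2\leq4\int\big(|d\phi|^2+V\phi^2\big).
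\]
\end{lem}
\begin{proof}
Put $\xi=d\log a$, $\eta=d\log b$ and $\zeta=(\xi+\eta)/2$. Testing $La\geq0$ against $\phi^2/a$ gives
\[
 \int|\xi|^2\phi^2\leq\int\big(2\phi\langle d\phi,\xi\rangle+V\phi^2\big).
\]
Average this with the same inequality for $\eta$. The result follows since $\frac12(|\xi|^2+|\eta|^2)=|\zeta|^2+\frac14|\xi-\eta|^2$ and $2\phi\langle d\phi,\zeta\rangle-|\zeta|^2\phi^2\leq|d\phi|^2$.
\end{proof}

\subsection{Von Neumann dimension}\label{S:vn}
Let $\pi:\wt M\to M$ be a regular Riemannian cover with group $\Gamma$. Let $\cH$ be a closed $\Gamma$-invariant space of $L^2$ sections of a Euclidean vector bundle pulled back from $M$. If $\{e_i\}$ is an orthonormal basis of $\cH$, the function $\sum_i|e_i|^2$ is independent of the basis almost everywhere, so it descends to a function $\rho_\cH$ on $M$. By definition,
\[
 \dim_\Gamma\cH=\int_M\rho_\cH.
\]
We use the standard fact that $\dim_\Gamma\cH\leq m$ whenever there is a bounded injective equivariant map $\cH\to\ell^2(\Gamma)^m$ \cite{Atiyah}, \cite[Ch.~1]{Lueck}. All our Hilbert spaces are real, and the fact applies after complexification.

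The {\em multiplicity} of a set $B\subset\wt M$ is the supremum of the number of points of $B$ in a $\Gamma$-orbit. Compact sets have finite multiplicity.

\begin{lem}\label{L:HS}
If $B\subset \wt M$ is compact and has multiplicity at most $\mu$, then the restriction operator $1_B:\cH\to L^2$ satisfies
\[
 \norm{1_B|_\cH}^2\leq\norm{1_B|_\cH}^2_{\mathrm{HS}}\leq\mu\int_{\pi(B)}\rho_\cH.
\]
\end{lem}
\begin{proof}
The square of the Hilbert--Schmidt norm is $\sum_i\int_B|e_i|^2=\int_B\pi^*\rho_\cH$.
\end{proof}

\section{A Fredholm extension of the Dirac operator}\label{S:fred}

Throughout this section we assume the following.
\begin{enumerate}[{\normalfont (M1)}]
\item $M$ is a complete, connected, noncompact Riemannian spin manifold without boundary, of dimension $n\equiv4$ mod $8$.
\item $\scal\geq0$ outside a compact subset of $M$.
\item $\pi:\wt M\to M$ is a connected regular cover with group $\Gamma$, carrying the lifted metric and spin structure.
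\end{enumerate}
By (M2) we may fix $0\leq V\in C_c^\infty(M)$, not identically zero, with $\frac14\scal+V\geq0$. Functions on $M$ are identified with their lifts.

In these dimensions the half spinor bundles $S^\pm$ are quaternionic. The quaternions act on the right, and this action is parallel and commutes with Clifford multiplication. We regard $S^\pm$ as real vector bundles.

\subsection{The energy space}
Let $W^\pm$ be the completion of $C_c^\infty(\wt M;S^\pm)$ in the norm
\begin{equation}
 \norm\psi_W^2=\int\big(|D\psi|^2+2V|\psi|^2\big)=\int\big(|\nabla\psi|^2+Q|\psi|^2\big),
 \qquad Q=\tfrac14\scal+2V\geq V.
 \label{E:W}
\end{equation}
The second equality is the Lichnerowicz formula. On a compact connected smooth domain $A\subset\wt M$ on which $V$ is not identically zero, the Poincar\'e inequality gives
\begin{equation}
 \norm\psi^2_{H^1(A)}\leq C_A\int_A\big(|\nabla\psi|^2+V|\psi|^2\big).
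 \label{E:poincare}
\end{equation}
Hence $W^\pm$ embeds continuously in $H^1_{\mathrm{loc}}$, and it contains the compactly supported $H^1$ spinors. The map
\[
 \iota\psi=(\nabla\psi,Q^{1/2}\psi)
\]
is an equivariant isometry of $W^\pm$ into an $L^2$ space of the kind considered in \S\ref{S:vn}. By Kato's inequality and Lemma~\ref{L:hardy}, any two supersolutions $a,b$ on $\wt M$ satisfy
\begin{equation}
 \int|d\log(a/b)|^2|\psi|^2\leq4\norm\psi_W^2,\qquad\psi\in W^\pm.
 \label{E:spinhardy}
\end{equation}

\subsection{The defect spaces}
The Dirac operator extends to a bounded equivariant map
\[
 D:W^+\to L^2(\wt M;S^-).
\]
Let $D^*$ be its Hilbert space adjoint. Let $\cK\subset W^+$ and $\cC\subset L^2(\wt M;S^-)$ be the spectral subspaces of $D^*D$ and $DD^*$ for the interval $[0,\frac12]$, and let $P$ be the orthogonal projection of $W^+$ onto $\cK$.

\begin{prop}\label{P:fred}
\mbox{}
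\begin{enumerate}[{\normalfont (a)}]
\item The operator
\[
 T:W^+\oplus\cC\to L^2(\wt M;S^-)\oplus\cK,\qquad T(\psi,c)=(D\psi+c,P\psi),
\]
is invertible, with $\norm{T^{-1}}\leq\sqrt2$.
\item The spaces $\iota\cK$ and $\cC$ have finite $\Gamma$-dimension.
\end{enumerate}
\end{prop}
\begin{proof}
(a) By the polar decomposition, $D$ maps $\cK$ into $\cC$ with norm at most $1/\sqrt2$, and maps $\cK^\perp$ isomorphically onto $\cC^\perp$ with inverse of norm at most $\sqrt2$. If $e=e'+e''\in\cC\oplus\cC^\perp$, the unique solution of $T(\psi,c)=(e,k)$ is
\[
 \psi=k+D^{-1}e'',\qquad c=e'-Dk.
\]
It satisfies $\norm\psi^2+\norm c^2\leq2\norm e^2+2\norm k^2$.

(b) Choose a domain $A$ as in \eqref{E:poincare} whose translates cover the support of $V$ in $\wt M$. Since $A$ has finite multiplicity,
\[
 \sum_{\gamma\in\Gamma}\norm\psi^2_{H^1(\gamma A)}\leq C\norm\psi_W^2.
\]
By Rellich's theorem, for any $\delta>0$ there is a bounded linear map $\lambda_0:H^1(A;S^\pm)\to\R^m$ on whose kernel $\norm\psi^2_{L^2(A)}\leq\delta\norm\psi^2_{H^1(A)}$. Applying $\lambda_0$ to all translates of $\psi$ gives a bounded equivariant map $\lambda:W^\pm\to\ell^2(\Gamma)^m$. On its kernel,
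\[
 \int V|\psi|^2\leq C\delta(\sup V)\norm\psi_W^2.
\]
Fix $\delta$ with $C\delta\sup V<\frac14$. Then \eqref{E:W} shows that
\begin{equation}
 \norm{D\psi}^2>\tfrac12\norm\psi_W^2\qquad\text{for }0\neq\psi\in\ker\lambda.
 \label{E:coercive}
\end{equation}
Thus $\lambda$ is injective on $\cK$, and $\dim_\Gamma\iota\cK\leq m$.

The operator $D^*$ maps the orthogonal complement of $\ker D^*$ in $\cC$ injectively into $\cK$, so this complement also has dimension at most $m$. Finally, $\ker D^*$ consists of the $L^2$ solutions of $D\chi=0$. By completeness there are compactly supported cutoffs $0\leq\phi_i\leq1$ which tend to $1$ and satisfy $\sup|d\phi_i|\to0$. The first expression in \eqref{E:W} shows that $\phi_i\chi$ is a Cauchy sequence in $W^-$. Hence $\ker D^*$ is boundedly included in $W^-$, and $\lambda$ is injective on it by \eqref{E:coercive}. Therefore $\dim_\Gamma\cC\leq2m$.
\end{proof}

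For compact $B\subset\wt M$, put
\[
 \kappa(B)=\max\big(\norm{1_B|_{\cC}},\ \norm{1_B|_{\iota\cK}}\big).
\]
Both operators are compact by Lemma~\ref{L:HS}. If $B$ has multiplicity at most $\mu$, the same lemma gives
\begin{equation}
 \kappa(B)^2\leq\mu\int_{\pi(B)}\rho,\qquad\rho:=\rho_\cC+\rho_{\iota\cK}\in L^1(M).
 \label{E:kappa}
\end{equation}
If $\psi\in W^+$ is supported in $B$, then $\langle\psi,k\rangle_W=\langle\iota\psi,1_B\iota k\rangle$ for $k\in\cK$. Hence $P$ is compact on the space of such $\psi$, and there
\begin{equation}
 \norm{P\psi}_W\leq\kappa(B)\norm\psi_W.
 \label{E:Psmall}
\end{equation}

\subsection{Gauge transformations}
Let $U:\wt M\to\Sp(1)$ be $C^1$ and equal to $1$ outside a compact set $B$. It acts on spinors by $R_U\psi=\psi\,\overline U$. This action is real linear, isometric on fibers, and commutes with Clifford multiplication. Define
\[
 \delta(U)=\sup\Big\{\big\lVert\,|dU|\,|\psi|\,\big\rVert_{L^2}:\psi\in W^+,\ \norm\psi_W\leq1\Big\}.
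\]

\begin{prop}\label{P:criterion}
If $\delta(U)\leq1/(10\sqrt n)$ and $\kappa(B)\leq1/10$, then $\alpha(U)=0$.
\end{prop}
\begin{proof}
By the second expression in \eqref{E:W}, $R_U$ is invertible on $W^+$ and has norm at most $1+\delta(U)$. The operator $a=R_U^{-1}DR_U-D$ has order zero, is supported in $B$, and satisfies $|a\psi|\leq\sqrt n\,|dU|\,|\psi|$.

Let $\cU=R_U\oplus1$, acting on both the domain and the target of $T$. Then
\[
 (\cU^{-1}T\cU-T)(\psi,c)=\big(a\psi+(R_U^{-1}-1)c,\ P(R_U-1)\psi\big).
\]
This operator is compact. By \eqref{E:Psmall}, its norm is at most
\[
 \sqrt n\,\delta(U)+2\kappa(B)+\big(2+\delta(U)\big)\kappa(B)<1/\sqrt2.
\]
By Proposition~\ref{P:fred}(a), the segment from $T$ to $\cU^{-1}T\cU$ consists of invertible operators. The mod 2 index $\epsilon(T,\cU)$ of Appendix~\ref{S:app} therefore vanishes. By Proposition~\ref{P:excision}, it equals $\alpha(U)$.
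\end{proof}

\section{The vanishing theorem}\label{S:vanish}

\begin{thm}\label{T:vanish}
Suppose $M$ satisfies {\normalfont(M1)} and {\normalfont(M2)}, and that $M=M_-\cup M_+$, where $M_\pm$ are closed domains meeting along their common boundary, a closed hypersurface $N$. Then $\alpha(N,f)=0$ for every smooth map $f$ from $M$ to a closed oriented surface $\Sigma$ of genus at least two.
\end{thm}

We may assume that $f$ is surjective on fundamental groups. Indeed, let $f':M\to\Sigma'$ be the lift of $f$ to the cover corresponding to $f_*\pi_1(M)$. A regular fiber of $f|_N$ is a disjoint union of regular fibers of $f'|_N$. So if $\alpha(N,f)\neq0$, then $\alpha(N,f')\neq0$. In that case no fiber of $f'|_N$ is empty, so $\Sigma'$ is compact, and we may replace $f$ by $f'$.

Give $\Sigma$ a hyperbolic metric, put $\Gamma=\pi_1(\Sigma)$, and let $\wt M$ be the pullback of the universal cover $\wt\Sigma$. Then (M3) holds. The map $f$ lifts to an equivariant map $\wt f:\wt M\to\wt\Sigma$, which is proper on $\pi^{-1}(\Omega)$ for each compact $\Omega\subset M$.

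We will construct $U$ from three real functions on $\wt M$. One runs out along the end, and the other two serve as coordinates on $\wt\Sigma$. Each is the logarithm of a ratio of supersolutions, so by \eqref{E:spinhardy} a rescaling makes $\delta(U)$ small. The main point is that the support of $U$ has a multiplicity bound which does not deteriorate as the support moves out the end. Then \eqref{E:kappa} makes $\kappa(B)$ small as well.

\subsection{The radial direction}

\begin{lem}\label{L:radial}
For every compact $K\subset M$ and every $h>0$ there is a function $\sigma\leq0$ on $M$ such that
\begin{enumerate}[{\normalfont (a)}]
\item $\sigma$ is the logarithm of a ratio of supersolutions;
\item $\sigma$ has compact support and is smooth where it is negative;
\item $\sigma<-h$ on $K$.
\end{enumerate}
\end{lem}
\begin{proof}
Apply \S\ref{S:hardy} on $M$. Let $u=u_M$, and let $u_j$ be the solution of $Lu_j=V$ on $\Omega_j$ with zero boundary values, extended by zero. Take $j$ so large that $\Omega_j$ contains the support of $V$.

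The outward normal derivative of $u_j$ on $\partial\Omega_j$ is nonpositive, so $Lu_j\leq V$ weakly on $M$. Hence $L(u-u_j)\geq0$. On $\Omega_j$ the function $u-u_j$ is annihilated by $L$ and has positive boundary values, so it is positive. Thus $u$ and $u-u_j$ are supersolutions, and
\[
 \sigma=\log\big((u-u_j)/u\big)
\]
satisfies (a) and (b). Since $u_j\to u$ uniformly on $K$, it satisfies (c) for large $j$.
\end{proof}

Supersolutions lift to supersolutions, so \eqref{E:spinhardy} applies to $\sigma$ on $\wt M$.

\subsection{The hyperbolic directions}
Decompose $\Sigma$ into pairs of pants with geodesic boundary, and cut one of these into two ideal triangles \cite[\S3.9]{Thurston}. A lift of one of them is an open ideal triangle $\Delta\subset\wt\Sigma$ whose translates $\gamma\Delta$, $\gamma\in\Gamma$, are pairwise disjoint. The complement of its closure $\overline\Delta$ in $\wt\Sigma$ consists of three open half planes $\Pi_1,\Pi_2,\Pi_3$.

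Using the potentials \eqref{E:potential} on $\wt M$, associate to each $p\in\wt M$ the probability measure
\[
 m_p(E)=u_{\wt f^{-1}(E)}(p)\big/u_{\wt M}(p),\qquad E\subset\wt\Sigma.
\]
Then $m_{\gamma p}(\gamma E)=m_p(E)$, and $m_p(E)$ is continuous in $p$. Fix a nonempty relatively compact open set $O\subset\wt M$ on which $V>0$. Since $\Gamma$ acts cocompactly on $\wt\Sigma$, each half plane contains a translate of $\wt f(O)$, so $m_p(\Pi_i)>0$. Define the $C^1$ map
\begin{equation}
 \Phi:\wt M\to\R^2,\qquad
 \Phi(p)=\Big(\log\frac{m_p(\Pi_1)}{m_p(\Pi_3)},\ \log\frac{m_p(\Pi_2)}{m_p(\Pi_3)}\Big).
 \label{E:Phi}
\end{equation}
Both components are logarithms of ratios of supersolutions.

\begin{lem}\label{L:proper}
There is a diffeomorphism $v:\wt\Sigma\to\R^2$ such that, for each compact $\Omega\subset M$, the restriction of $\Phi$ to $\pi^{-1}(\Omega)$ is proper and properly homotopic to that of $v\circ\wt f$.
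\end{lem}
\begin{proof}
Let $v_i(z)$ be the angle, divided by $2\pi$, subtended at $z\in\wt\Sigma$ by the arc at infinity of $\Pi_i$. The orientation preserving isometries of $\wt\Sigma$ act simply transitively on positively ordered ideal triples. Hence $(v_1,v_2,v_3)$ is a diffeomorphism onto the open 2-simplex, and we take
\[
 v=\big(\log(v_1/v_3),\ \log(v_2/v_3)\big).
\]

Write $\pi^{-1}(\Omega)=\Gamma A$ with $A$ compact. By Dini's theorem on $A$ and equivariance, there is a function $\tau$, with $\tau(r)\to0$ as $r\to\infty$, such that
\[
 m_p\{z:d(z,\wt f(p))\geq r\}\leq\tau(r),\qquad p\in\pi^{-1}(\Omega).
\]
Thus both $m_p(\Pi_i)$ and $v_i(\wt f(p))$ are small when $\wt f(p)$ is far from $\Pi_i$. The three closed arcs at infinity have no common point, so $\max_id(z,\Pi_i)\to\infty$ as $z\to\infty$.

Next, every point of $\wt\Sigma$ is within distance $1$ of $\Pi=\Pi_1\cup\Pi_2\cup\Pi_3$. So there is $r_1$ such that, for every $z$, some translate $\wt f(\gamma O)$ lies both in $\Pi$ and in the ball of radius $r_1$ about $z$. Only finitely many translates of $\wt f(O)$ come within $r_1$ of $\wt f(A)$, and for each of these $u_{\gamma O}/u_{\wt M}$ has a positive minimum on $A$. By equivariance, there is $c_0>0$ with $m_p(\Pi)\geq c_0$ for all $p\in\pi^{-1}(\Omega)$.

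Now consider the positive functions
\[
 l_i(p,t)=(1-t)\,m_p(\Pi_i)+t\,v_i(\wt f(p)),\qquad0\leq t\leq1.
\]
Their sum is at least $c_0$. Their minimum tends to zero, uniformly in $t$, as $p\to\infty$ in $\pi^{-1}(\Omega)$. Therefore $\big(\log(l_1/l_3),\log(l_2/l_3)\big)$ is a proper homotopy from $\Phi$ to $v\circ\wt f$.
\end{proof}

The next lemma is the step which has no counterpart for a torus. It is a form of the count of ideal triangles behind the Milnor--Wood inequality \cite{Wood}, and the bound in it does not involve the metric on $M$.

\begin{lem}\label{L:mult}
For $\Lambda>0$, the set $\{|\Phi|\leq\Lambda\}\subset\wt M$ has multiplicity at most
\[
 \mu(\Lambda)=3+216\,e^{6\Lambda}.
\]
\end{lem}
\begin{proof}
We claim that the sets $\gamma\Pi_1\times\gamma\Pi_2\times\gamma\Pi_3\subset\wt\Sigma^3$ are pairwise disjoint. Let $\gamma\neq1$. The triangle $\gamma\Delta$ lies in one of the $\Pi_i$, say $\Pi_1$. The connected open set $\wt\Sigma\setminus\overline\Pi_1$ then misses $\gamma\overline\Delta$, so it lies in a single half plane $\gamma\Pi_k$. It contains $\Pi_2$ and $\Pi_3$. Hence $\Pi_2\cap\gamma\Pi_2$ and $\Pi_3\cap\gamma\Pi_3$ cannot both be nonempty, which proves the claim.

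Applying the product measure $m_p\times m_p\times m_p$ gives
\begin{equation}
 \sum_{\gamma\in\Gamma}m_p(\gamma\Pi_1)\,m_p(\gamma\Pi_2)\,m_p(\gamma\Pi_3)\leq1.
 \label{E:triple}
\end{equation}

Fix $p$, and consider the $\gamma$ with $|\Phi(\gamma^{-1}p)|\leq\Lambda$. For these, any two of the numbers $m_p(\gamma\Pi_i)$ have ratio at most $e^{2\Lambda}$. A point of $\wt\Sigma$ lies in at most two of the closed triangles $\gamma\overline\Delta$, so at most three $\gamma$ satisfy $m_p(\gamma\overline\Delta)>\frac12$. For the others $\sum_im_p(\gamma\Pi_i)\geq\frac12$, so each $m_p(\gamma\Pi_i)$ is at least $e^{-2\Lambda}/6$. By \eqref{E:triple} there are at most $216\,e^{6\Lambda}$ of these.
\end{proof}

\subsection{Proof of Theorem~\ref{T:vanish}}
Fix a smooth map $\omega:\R^3\to\Sp(1)$, equal to $1$ outside the ball of radius $\frac12$, for which $-1$ is a regular value with $\omega^{-1}(-1)=\{0\}$. We make three choices in order.
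\begin{enumerate}[(1)]
\item Choose $\Lambda$ so large that $\sqrt{12}\,\Lambda^{-1}\sup|d\omega|\leq1/(10\sqrt n)$.
\item Choose a compact set $K\supset N$ so large that $\mu(\Lambda)\int_{M\setminus K}\rho\leq1/100$. This is possible because the function $\rho$ in \eqref{E:kappa} is integrable.
\item Choose $\sigma$ as in Lemma~\ref{L:radial} with $\sigma<-4\Lambda$ on $K$, and a regular value $\sigma_0\in(-3\Lambda,-2\Lambda)$ of $\sigma$.
\end{enumerate}
Put
\[
 \Psi=\Lambda^{-1}(\sigma-\sigma_0,\Phi):\wt M\to\R^3,\qquad
 B=\{p\in\pi^{-1}(M_+):|\Psi(p)|\leq1\}.
\]
On $B$ we have $-4\Lambda<\sigma<-\Lambda$. So $\pi(B)$ lies in the compact support of $\sigma$ and misses $K$. By Lemma~\ref{L:proper}, $B$ is compact. Define $U=\omega\circ\Psi$ on $\pi^{-1}(M_+)$ and $U=1$ elsewhere. This is a $C^1$ map, equal to $1$ outside $B$.

Applying \eqref{E:spinhardy} to $\sigma$ and to the two components of $\Phi$ gives
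\[
 \int|d\Psi|^2|\psi|^2\leq12\,\Lambda^{-2}\norm\psi_W^2,
\]
so $\delta(U)\leq1/(10\sqrt n)$ by (1). By Lemma~\ref{L:mult}, $B$ has multiplicity at most $\mu(\Lambda)$, so $\kappa(B)\leq1/10$ by \eqref{E:kappa} and (2). Proposition~\ref{P:criterion} now gives $\alpha(U)=0$.

It remains to show that $\alpha(U)=\alpha(N,f)$. Let $N'=M_+\cap\{\sigma=\sigma_0\}$. The compact manifold $M_+\cap\{\sigma\leq\sigma_0\}$ has boundary $N\sqcup N'$, so $\alpha(N',f)=\alpha(N,f)$. By Lemma~\ref{L:proper}, replacing $\Phi$ with $v\circ\wt f$ changes $U$ by a compactly supported homotopy. After adding a constant to $v$, we may assume that $z_0=v^{-1}(0)$ is a regular value of $\wt f$ on $\pi^{-1}(N')$. The fiber of the new map over $-1$ is then the regular fiber
\[
 \pi^{-1}(N')\cap\wt f^{-1}(z_0).
\]
The projection $\pi$ identifies it, together with its framing, with a regular fiber of $f|_{N'}$. Orientations are immaterial, since $\alpha$ takes values in $\Z/2$. Hence $\alpha(U)=\alpha(N',f)$, which completes the proof. \qed

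\section{Ends of four-manifolds}\label{S:ends}

Suppose $N$ is closed and connected and that $N\times[0,\infty)$ has a complete metric with $\scal\geq0$ outside a compact set. Reflecting the metric, and smoothing it near $N\times\{0\}$, gives a complete metric on $N\times\R$ which satisfies (M2). Spin structures and maps extend from $N$ to $N\times\R$. Thus Theorem~\ref{T:vanish} proves part (a) of the main theorem.

\subsection{Cross sections}
The existence of such a metric passes to finite covers of $N$. Part (b) therefore follows from (a) and the next result.

\begin{prop}\label{P:3mfd}
Let $N$ be a closed connected orientable 3-manifold with a prime summand whose fundamental group is not virtually solvable. Then there are a connected finite cover $N'$ of $N$, a spin structure on $N'$, and a map $f$ from $N'$ to a closed oriented surface of genus at least two, such that $\alpha(N',f)=1$.
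\end{prop}
\begin{proof}
If $N=Y\#Z$ and $Y'\to Y$ is a finite cover, then $N$ has a finite cover of the form $Y'\#Z\#\cdots\#Z$. A spin structure on $Y'$ extends to it, and composing $f$ with the collapse onto $Y'$ does not change $\alpha$. So we may assume $N$ is prime.

By geometrization \cite[Ch.~1]{AFW}, one of the following holds: $N$ has a hyperbolic piece; $N$ is Seifert fibered over a hyperbolic orbifold; or $N$ is a non-geometric graph manifold.

In the first case $N$ has positive simplicial volume. A theorem of Sun \cite{Sun} states that a closed oriented 3-manifold of positive simplicial volume has a finite cover which maps with degree one to any prescribed closed oriented 3-manifold. Let $(f,\theta):N'\to\Sigma\times S^1$ be such a map, with $\Sigma$ of genus two, and let $C$ be a regular fiber of $f$. The class in $H^1(N';\Z/2)$ defined by $\theta$ takes the value $1$ on $[C]$. Changing a spin structure on $N'$ by this class therefore changes the induced structure on an odd number of components of $C$. For one of the two spin structures, $\alpha(N',f)=1$.

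In the other two cases, $N$ has a finite cover $N_1$ containing a $\pi_1$-injective submanifold which is an oriented circle bundle over a compact orientable surface of genus at least two. In the Seifert case this submanifold is all of $N_1$. For graph manifolds, see \cite[Lemma~2.1]{KL}.

Let $t\in\pi_1(N_1)$ be the class of the fiber, which has infinite order. The manifold $N_1$ is Haken, so abelian subgroups of $\pi_1(N_1)$ are separable \cite{Hamilton}. Separating $t$ from $\langle t^2\rangle$ gives a finite quotient in which $t$ has even order. Let $N'\to N_1$ be the corresponding regular cover, and give it a spin structure pulled back from $N_1$.

A component $Y'$ of the preimage of the submanifold is a circle bundle over a surface $F'$ of genus at least two. Each of its fibers covers a fiber in $N_1$ with even degree, compatibly with the framings given by the bundle projections. Either spin structure on a circle becomes periodic on a connected cover of even degree. Hence the fibers of $Y'$ have $\alpha$-invariant $1$.

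If $F'$ is closed, take $f$ to be the bundle projection. Otherwise, write $F'$ as a closed surface $\Sigma$ with some open discs removed, all contained in one larger disc. Compose $Y'\to F'\subset\Sigma$ with a smooth map $\Sigma\to\Sigma$ which sends a closed disc, containing the larger one in its interior, to a point, and which is a diffeomorphism between the complements. The composite extends by a constant to a map $f:N'\to\Sigma$, whose regular fiber is a single fiber of $Y'$.
\end{proof}

For part (c), the closed 3-manifolds with virtually nilpotent fundamental group are those modeled on $S^3$, $S^2\times\R$, $\R^3$ or $\Nil$ \cite[Ch.~1]{AFW}. Necessity thus follows from (b). Sufficiency is Lott's construction \cite[Theorem~2 and \S4]{Lott}.

\begin{rmk}
A solvable subgroup of a hyperbolic surface group is cyclic. Hence $\alpha(N,f)=0$ for all $f$ when $N$ is modeled on $\Sol$, and Theorem~\ref{T:vanish} gives no information in that case.
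\end{rmk}

\subsection{Contractible manifolds}
We prove part (d). Given (b), the topological argument is that of \cite{CMM}.

The boundary $\partial X$ is an integral homology sphere, and so is each of its prime summands. Part (b) applies to a collar of the end. Closed manifolds modeled on $S^2\times\R$, $\R^3$, $\Nil$ or $\Sol$ have nontrivial solvable fundamental groups, so they are not homology spheres. Hence every summand is spherical, and
\[
 \partial X=kY\,\#\,l(-Y),
\]
where $Y$ is the Poincar\'e sphere and $kY$ denotes a $k$-fold connected sum.

By Donaldson's theorem \cite{Donaldson}, $Y$ has infinite order in the homology cobordism group, so $k=l$. Taubes \cite[Proposition~1.7]{Taubes} showed that if a homology sphere $Z$ bounds a simply connected smooth 4-manifold with non-diagonalizable definite intersection form, then $Z\#(-Z)$ bounds no contractible smooth 4-manifold. For $k>0$ this applies to $Z=kY$, which bounds a boundary connected sum of $E_8$ plumbings. Hence $k=0$ and $\partial X=S^3$.

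By Freedman's theorem \cite{Freedman}, the interior of $X$ is homeomorphic to $\R^4$. If $X$ is a Mazur manifold, that is, built from one handle of each of the indices $0$, $1$ and $2$, then Gabai's Property R theorem \cite{Gabai} shows that $X$ is diffeomorphic to the 4-ball. \qed

\appendix
\section{The mod 2 index}\label{S:app}

Let $T:\mathcal X\to\mathcal Y$ be a Fredholm operator between real Hilbert spaces. Let $\cU$ denote a pair of bounded invertible operators, on $\mathcal X$ and on $\mathcal Y$, such that $\cU^{-1}T\cU-T$ is compact. Gluing the ends of $[0,1]\times\mathcal X$ and $[0,1]\times\mathcal Y$ by $\cU$ turns the segment
\[
 T_s=(1-s)T+s\,\cU^{-1}T\cU
\]
into a family of real Fredholm operators over the circle. We define $\epsilon(T,\cU)\in\Z/2$ to be the first Stiefel--Whitney number of its index bundle.

This number is additive under direct sums and invariant under norm continuous deformations of $\cU$ which preserve the compactness condition. It vanishes if $\cU=1$, and it vanishes if every $T_s$ is invertible.

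\subsection{Closed manifolds}
For the 4-sphere, the following computation is Witten's \cite{Witten}.

\begin{prop}\label{P:closed}
Let $Z$ be a closed spin manifold of dimension $8k+4$, with Dirac operator $D_Z:H^1(Z;S^+)\to L^2(Z;S^-)$, and let $U:Z\to\Sp(1)$ be $C^1$. Then $\epsilon(D_Z,R_U)=\alpha(U)$.
\end{prop}
\begin{proof}
Both sides are homotopy invariant, so we may assume $U$ is smooth, with regular fiber $C=U^{-1}(-1)$. The family in question consists of the Dirac operators on the fibers of $\mathrm{pr}:Z\times S^1\to S^1$, twisted over the quaternions by the quaternionic line bundle $E$ with clutching function $U$.

By the index theorem for real families \cite{AS}, the index of this family, minus that of the constant untwisted family, is
\[
 \mathrm{pr}_!\big([E]-[\mathbb H]\big)\in KO^{-8k}(S^1)=KO(S^1).
\]
Here $[E]-[\mathbb H]$ lies in $KSp(Z\times S^1)=KO^4(Z\times S^1)$.

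The bundle $E$ is the pullback of the Hopf bundle under the map $Z\times S^1\to S^3\wedge S^1=S^4$ induced by $U$. The reduced class of the Hopf bundle generates $\wt{KO}{}^4(S^4)=\Z$, so up to sign it is the pushforward of $1$ from a point. By transversality, $[E]-[\mathbb H]=\pm i_!(1)$, where $i$ is the inclusion of the framed submanifold $C\times\{\mathrm{pt}\}$.

The map $\mathrm{pr}\circ i$ factors through a point. Hence $\mathrm{pr}_!\,i_!(1)$ is the image of $\alpha(C)$ under the isomorphism $KO^{-8k-1}(\mathrm{pt})\cong\wt{KO}(S^1)$. The latter group is detected by the first Stiefel--Whitney class.
\end{proof}

\subsection{Excision}
We transfer this formula to $\wt M$ by the usual rotation argument for relative index theorems; compare \cite[\S4]{GL}.

\begin{prop}\label{P:excision}
Let $T$ be as in Proposition~\ref{P:fred}. Let $U:\wt M\to\Sp(1)$ be $C^1$ and equal to $1$ outside a compact set $B$, and put $\cU=R_U\oplus1$. Then $\epsilon(T,\cU)=\alpha(U)$.
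\end{prop}
\begin{proof}
Let $Z$ be the double of a compact smooth domain in $\wt M$ containing $B$ in its interior. Give $Z$ a spin structure and a metric which agree with those of $\wt M$ on an open neighborhood $O_B$ of $B$. Extend $U$ by $1$ to $Z$; this does not change $\alpha(U)$.

Choose $\chi\in C_c^\infty(O_B)$ with $\chi=1$ on $B$. For $0\leq\theta\leq\pi/2$, let
\[
 J_\theta=\begin{pmatrix}\cos\theta\chi&-\sin\theta\chi\\ \sin\theta\chi&\cos\theta\chi\end{pmatrix}
\]
act on pairs consisting of a spinor on $\wt M$ and a spinor on $Z$. The off-diagonal entries make sense because they are supported in $O_B$. Extend $J_\theta$ by the identity on the summands $\cC$ and $\cK$. This gives norm continuous paths of invertible operators on the domain and the target of $T\oplus D_Z$.

The operators $J_\theta$ commute with $T\oplus D_Z$ modulo compact operators. Indeed, the commutator with the Dirac operators has order zero and compact support, so it is compact by Rellich's theorem. The remaining terms are compactly supported multiplications restricted to $\cC$ or followed by $P$. These were shown to be compact in \S\ref{S:fred}.

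Thus $J_\theta(\cU\oplus1)J_\theta^{-1}$ is an admissible deformation. Since $\chi=1$ wherever $U\neq1$, it joins $\cU\oplus1$ to $1\oplus R_U$. Therefore
\[
 \epsilon(T,\cU)=\epsilon(T\oplus D_Z,\,\cU\oplus1)=\epsilon(T\oplus D_Z,\,1\oplus R_U)=\epsilon(D_Z,R_U),
\]
and the right side is $\alpha(U)$ by Proposition~\ref{P:closed}.
\end{proof}

\end{document}
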